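# Beyond-Krylov Convergence in Input-Sparsity Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Krylov method spends one matrix-vector product on each large outlying singular value of a linear system. Kaczmarz++ and its successors avoid this cost, but their guarantees are at least quadratic in the rank, however sparse the matrix is.

We show that a system with $N$ nonzero entries can be solved to high accuracy in $\tilde O(N\kappa_k+k^3)$ arithmetic operations, where $\kappa_k$ is the condition number without the top $k$ singular values. Nothing is assumed about incoherence or the sparsity pattern, and $\kappa_k$ may be replaced by an average over the next $\sqrt N$ singular values. With matrix multiplication of any exponent $\omega>9/4$, the cost is $\tilde O(N\kappa_k+k^\omega)$ whenever $\kappa_k=O(1)$ or $N\ge k^{9/4+c}$ for a constant $c>0$. This answers a question from a recent Simons workshop in full for classical matrix multiplication, and in these two ranges for fast multiplication.

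## 1 Introduction

Let $A\in\mathbb R^{m\times n}$ have $N$ nonzero entries, rank $r$, and singular values $\sigma_1\ge\dots\ge\sigma_r>0$. Many systems $Ax=b$ are ill-conditioned only because of a few large singular values. The conditioning that remains without the top $k$ of them is measured by

$$\kappa_k=\frac{\sigma_{k+1}}{\sigma_r}\qquad\text{or}\qquad \bar\kappa_{k,p}=\Big(\frac1{r-k}\sum_{i=k+1}^r\frac{\sigma_i^p}{\sigma_r^p}\Big)^{1/p}.$$

Dereziński, Needell, Rebrova and Yang [DNRY25] showed that their Kaczmarz++ algorithm handles the outliers more cheaply than Krylov methods on dense inputs. Dereziński and Sidford [DS25] then improved the bound for matrices of full column rank. Omitting the factor $\log(1/\epsilon)$, the costs are

$$\text{(Krylov, [AL86])}\qquad \tilde O\big(Nk+N\kappa_k\big),\tag{1.1}$$

$$\text{(Kaczmarz++, [DNRY25, Thm. 4.5])}\qquad \tilde O\big(mn+rk^2+nr\,\bar\kappa_{k,2}\big),\tag{1.2}$$

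$$\text{([DS25], any fixed }p>1/2)\qquad \tilde O\big(N+k^\omega+r^2\,\bar\kappa_{k,p}\big).\tag{1.3}$$

Here $\omega\in(2,3]$ is the exponent of the matrix multiplication algorithm in use. For a sparse square matrix, (1.1) makes $k$ passes over the input, while (1.2) and (1.3) are at least quadratic in $n$. The problem list [A+26, §2.4] asks whether $\tilde O(N\kappa_k+k^\omega)$ operations suffice. It also asks whether a bound proportional to $N$ can use an averaged condition number.

We address both questions. Fix $p\in(1/2,1]$, put $\sigma_i=\sigma_r$ for $i>r$, and average over a window of $w$ singular values:

$$\hat\kappa_k=\Big(\frac1w\sum_{i=k+1}^{k+w}\frac{\sigma_i^p}{\sigma_r^p}\Big)^{1/p},\qquad w=\min\{\lceil\sqrt N\rceil,\ r\}.\tag{1.4}$$

Using only classical matrix multiplication, our algorithm takes

$$\text{(Theorem 4.5)}\qquad \tilde O\big(N+k^3+w^2\hat\kappa_k\big)\ \le\ \tilde O\big(N\kappa_k+k^3\big)\quad\text{operations}.\tag{1.5}$$

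Each term on the left is at most the corresponding term of (1.2). For the last one, $w\hat\kappa_k^p\le r\bar\kappa_{k,p}^p$ and $1/p<2$ give

$$w^2\hat\kappa_k\le r^2\bar\kappa_{k,p}\le nr\,\bar\kappa_{k,2}.$$

For example, take an invertible $n\times n$ matrix with $N=O(n)$, $k=n^{1/3}$ and $\kappa_k=O(1)$. Then (1.1) is $n^{4/3}$, both (1.2) and (1.3) are $n^2$, and (1.5) is nearly linear in $n$.

With fast matrix multiplication of exponent $\omega>9/4$, we obtain

$$\text{(Corollary 4.6)}\qquad \tilde O\big(N\kappa_k+k^\omega\kappa_k^{3-\omega}\big).\tag{1.6}$$

The factor $\kappa_k^{3-\omega}$ disappears once $N\ge k^{9/4+c}$. The threshold $9/4$ comes out of our analysis, and it coincides with the current bound on the matrix multiplication exponent [Ope26, ABZ26]. In particular, systems with $\kappa_k=O(1)$ are solved in $\tilde O(N+k^\omega)$ operations, the cost of reading the input plus that of one dense $k\times k$ inversion.

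**Main contributions.** The result rests on three ingredients.

1. *Two-sided sampling.* At regularization $\lambda$, we sample rows and then columns so that only about $k^2+N/\lambda$ nonzeros survive, for any sparsity pattern (Section 3).
2. *Peeling.* We find the sampling probabilities without solving the system that they are meant to precondition (Section 3.1).
3. *Sparse deflation.* Only $N/\lambda^2$ of the surviving nonzeros need subspace iteration. The others form a low-rank matrix plus a matrix of small norm (Section 4.1).

**Further considerations and limitations.**

1. *The remaining range.* For $\omega<3$, we do not prove the bound $\tilde O(N\kappa_k+k^\omega)$ in general when $\kappa_k$ is polynomially large and $N\le k^{9/4+o(1)}$. In that range (1.3) can be smaller than our bound.
2. *Logarithmic factors.* As in [DMY25, DS25], and unlike in (1.2), the hidden factors include powers of $\log(\sigma_1/\sigma_r)$. Their degree grows as $p\to1/2$.
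3. *Arithmetic.* We count exact operations on real numbers and make no claim about numerical stability or practical speed.

### 1.1 Overview of the Algorithm

Scale $A$ so that $\hat\kappa_k\sigma_r\approx1$. It suffices to invert $A^\top A+I$ approximately in about $N$ operations, because this preconditioner solves the original system in $\tilde O(\hat\kappa_k)$ steps.

**Recursion.** Raising the regularization from $1$ to $\lambda$ multiplies the number of solves by about $\sqrt\lambda$. In exchange, $A$ may be replaced by a sample of its rows and columns. If the sample has $N/\lambda$ nonzeros, the total work decreases.

**Sampling.** Row sampling alone does not achieve this, since about $k$ rows must be kept and they may contain most of the nonzeros. Column sampling thins out these rows, and only the $k^2$ entries lying in both an important row and an important column escape. The key fact is that row sampling does not, on average, make any column much more important. So both samples can be taken at the same $\lambda$.

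**Base case.** Each call to the last level uses a dense $k\times k$ matrix, for a total of $k^2\sqrt\lambda$ operations. Building that matrix costs $k^\omega+kN/\lambda^2$. The choice $\lambda=\sqrt k$ gives $N+k^\omega+k^{9/4}$.

> **Algorithm 1** (solver for $A^\top A+I$, with levels $\lambda_t=R^t$)
>
> 1. For $t=1,\dots,h+1$, peel the rows of $A$ at $\lambda_t$ and draw a row sample $B_t$.
> 2. For $t=1,\dots,h$, draw a common column sample $T_t$ for $B_t$ and $B_{t+1}$.
> 3. Split $B_hT_h=H+F+E$, run subspace iteration on $E$, and build a solver for level $h$.
> 4. For $t=h-1,\dots,0$, solve level $t$ by Chebyshev iteration preconditioned by level $t+1$.

### 1.2 Related work

Dereziński and Yang [DY24] solved $n\times n$ systems with $\kappa_k=O(1)$ in $\tilde O(n^2+nk^{\omega-1})$ operations by block Kaczmarz. Kaczmarz++ improved the dependence on the conditioning. Its authors note that it runs in $\tilde O(nk^2+N\bar\kappa_{k,2})$ operations on sparse inputs that are already incoherent. Section 6 explains why that bound should not be expected for all inputs.

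The closest work to ours is [DS25]. From it we take recursive preconditioning that alternates between rows and columns through the Woodbury identity. It builds on [DMY25], where a single sketch of size $s$ leaves about $\sqrt{n/s}$ iterations. Both papers use oblivious sketches, which shrink the dimensions but need not reduce the number of nonzeros of a sparse matrix. Deflation by subspace iteration on all of $A$, as in [MNS+18], costs $Nk$. Lower bounds for methods that only multiply by $A$ and $A^\top$ are given in [DEM26].

We also borrow ridge leverage score sampling [AM15, CMM17], the use of submatrices to overestimate scores [CLM+15], and score estimation by random projection [SS11]. Our analysis of subspace iteration [HMT11] through a regularized spectral approximation is close to that of [CD26]. Forming the Gram matrix of a Krylov block cheaply from a sparse starting block is an idea of [EGG+06].

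### 1.3 Notation

We assume that $A$ has no zero rows or columns, so $m,n\le N$. Let $\ell$ be an integer that is at least $\log_2(N\sigma_1/\sigma_r)$ and exceeds a sufficiently large constant depending on $p$. The notation $\tilde O$ hides factors polynomial in $\ell$ and in $\log(1/\delta)$, where $\delta$ is the failure probability. The letter $C$ denotes absolute constants.

For a matrix $X$ with rows $x_i^\top$, let $X_I$ consist of the rows in $I$. Let $\operatorname{size}(X)$ be the number of nonzeros plus the numbers of rows and columns. Define

$$G_\lambda(X)=X^\top X+\lambda I,\qquad \tau_i^\lambda(X)=x_i^\top G_\lambda(X)^{-1}x_i,\qquad d_\lambda(X)=\sum_i\tau_i^\lambda(X)=\sum_j\frac{\sigma_j^2(X)}{\sigma_j^2(X)+\lambda}.$$

We write $M\approx_cM'$ if $M/c\preceq M'\preceq cM$. A *solver* for a positive definite $M$ is a symmetric matrix $Z$, given implicitly, with $\frac12M^{-1}\preceq Z\preceq M^{-1}$. Its *cost* is the number of operations needed to apply it to a vector.

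An event is *likely* if it fails with probability at most $\ell^{-4}$. By Markov's inequality, a nonnegative random variable is likely to be at most $\ell^4$ times its mean. A run of our construction has $O(\ell)$ levels, with $O(\ell)$ score computations per level and $O(\ell)$ likely events per computation. So all of its likely events hold with probability at least $1/2$, in which case the run *succeeds*. The statements from Section 2.2 through Corollary 4.4 describe successful runs.

### 1.4 Organization

Section 2 analyzes the recursion, and Section 3 constructs its sparse levels. Section 4 treats the last level and proves the main theorem. Section 5 covers positive definite systems, and Section 6 shows the limits of averaging. Section 7 concludes.

## 2 Recursive Preconditioning via Two-Sided Ladders

This section puts the recursion of [DS25] in a form that allows every level to be sampled directly from the input. Let $R=(C_0\ell^2)^{1/(p-1/2)}$ for a large absolute constant $C_0$. Then $R=\tilde O(1)$ and $R\le2^\ell$.

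**Definition 2.1.** Suppose $\|X\|^2\le2^{3\ell}\lambda_0$, and let $\lambda_t=R^t\lambda_0$. A *ladder* of height $h$ for $(X,\lambda_0)$ consists of matrices $B_0=X,B_1,\dots,B_{h+1}$ and $T_0=I,T_1,\dots,T_h$ such that, with $C_t=\begin{bmatrix}B_t\\B_{t+1}\end{bmatrix}$,

$$G_{\lambda_t}(B_t)\approx_2G_{\lambda_t}(X)\quad\text{for }t\le h+1,\tag{L1}$$

$$G_{\lambda_t}\big((C_tT_t)^\top\big)\approx_2G_{\lambda_t}(C_t^\top)\quad\text{for }t\le h.\tag{L2}$$

We write $X_t=B_tT_t$ and $N_t=\operatorname{size}(C_tT_t)$.

Both conditions remain true when $\lambda_t$ is increased, and (L2) passes to each of the two blocks of $C_t$. By the minimax principle,

$$\sigma_i^2(X_t)\le2\sigma_i^2(B_t)+\lambda_t\le4\sigma_i^2(X)+3\lambda_t.\tag{2.1}$$

**Theorem 2.2 (Cost of a ladder).** Given the matrices $C_tT_t$ of a ladder and a solver for $G_{\lambda_h}(X_h)$ of cost $W$, there is a solver for $G_{\lambda_0}(X)$ of cost

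$$\tilde O\Big(\sum_{t=0}^hR^{pt}N_t+R^{ph}W\Big).$$

### 2.1 Moving Between Levels

The first lemma is preconditioned Chebyshev iteration [GV61]. It takes $Z'=q(ZM)Z$ for a polynomial $q$ with $xq(x)\in[1-\eta,1]$ on $[a,b]$.

**Lemma 2.3.** Let $Z$ be symmetric with $aM^{-1}\preceq Z\preceq bM^{-1}$ for known $a,b>0$, and let $\eta\in(0,1/2]$. A symmetric $Z'$ with $(1-\eta)M^{-1}\preceq Z'\preceq M^{-1}$ can be applied using $O(\sqrt{b/a}\log(1/\eta))$ products with $Z$ and $M$.

**Lemma 2.4 (after [DMY25, DS25]).** Suppose $\|X\|^2\le2^{O(\ell)}\lambda$. A solver for any $M\approx_4G_\lambda(X^\top)$ gives a solver for $G_\lambda(X)$ that uses $O(\ell)$ calls and $O(\ell)$ products with $X$ and $X^\top$.

*Proof.* Lemma 2.3 gives $Y$ with $(1-\eta)G_\lambda(X^\top)^{-1}\preceq Y\preceq G_\lambda(X^\top)^{-1}$. Let $Z=(I-X^\top YX)/\lambda$. The Woodbury identity gives

$$G_\lambda(X)^{-1}\preceq Z\preceq G_\lambda(X)^{-1}+\frac\eta\lambda I.$$

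If $\eta\le\lambda/(\|X\|^2+\lambda)$, then $Z/2$ is a solver. ∎

The next lemma shows that two row samples remain equivalent after a common column sample.

**Lemma 2.5.** In a ladder, $G_{\lambda_{t+1}}(B_tT_t)\approx_{27}G_{\lambda_{t+1}}(B_{t+1}T_t)$.

*Proof.* Let $\lambda=\lambda_{t+1}$, and let $B,B'$ be $B_t,B_{t+1}$ in either order. Put $G=G_\lambda(B')$, so that $B^\top B\preceq4G$ by (L1). Define $U=BG^{-1}B'^\top$ and $D=\lambda BG^{-1}$. Then

$$B=UB'+D,\qquad UU^\top+DD^\top/\lambda=BG^{-1}B^\top\preceq4I.$$

Hence $\|U\|\le2$ and $\|D\|^2\le4\lambda$. Also $D=VC_t$, where $V$ has blocks $I$ and $-U$, so $\|V\|^2\le5$.

By (L2), $C_tT_tT_t^\top C_t^\top\preceq2C_tC_t^\top+\lambda I$. Multiplying by $V$ and $V^\top$ gives $\|DT_t\|^2\le13\lambda$. Therefore $\|BT_tx\|^2\le8\|B'T_tx\|^2+26\lambda\|x\|^2$ for every $x$. ∎

*Proof of Theorem 2.2.* Let $\lambda=\lambda_{t+1}$, and suppose we have a solver for $G_\lambda(X_{t+1})$ of cost $W_{t+1}$. As in (2.1), both $X_{t+1}$ and $B_{t+1}T_t$ have squared norm at most $4\|X\|^2+3\lambda\le2^{4\ell}\lambda$. Lemma 2.4 gives a solver for $G_\lambda(X_{t+1}^\top)$. By (L2) at levels $t+1$ and $t$,

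$$G_\lambda(X_{t+1}^\top)\approx_2G_\lambda(B_{t+1}^\top)\approx_2G_\lambda\big((B_{t+1}T_t)^\top\big).$$

A second use of Lemma 2.4 gives a solver for $G_\lambda(B_{t+1}T_t)$. By Lemma 2.5, it preconditions $G_{\lambda_t}(X_t)$ to condition number $O(R)$. So Lemma 2.3 gives a solver for $G_{\lambda_t}(X_t)$ of cost

$$W_t\le C_0\ell^2\sqrt R\,(W_{t+1}+N_t+N_{t+1})=R^p(W_{t+1}+N_t+N_{t+1}).$$

Unrolling this recurrence proves the theorem. ∎

### 2.2 Sketched Ladders and Score Estimation

We use two known ways of reducing the number of rows. All dimensions below are $2^{O(\ell)}$.

**Lemma 2.6.** Fix $X$ and $\lambda>0$. In each of the following cases, it is likely that $G_\lambda(\Pi X)\approx_2G_\lambda(X)$.

(a) $\Pi$ is a sparse sign sketch with $\tilde O(d)$ rows and $\tilde O(1)$ nonzeros per column, where $d\ge\max\{1,d_\lambda(X)\}$.

(b) $\Pi$ keeps each row $i$ independently with probability $\pi_i\ge\min\{1,L\tau_i^\lambda(X)\}$ and scales it by $\pi_i^{-1/2}$, where $L=C\ell$.

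Part (b) is the matrix Chernoff bound [Tro15], as used in [CMM17]. For (a), [CNW16, Thm. 1] and [Coh16] show that $O(d\log(d/\delta'))$ rows and $O(\log(d/\delta'))$ nonzeros per column give

$$\|U^\top\Pi^\top\Pi U-U^\top U\|\le\tfrac14\big(\|U\|^2+\|U\|_F^2/d\big)$$

with probability $1-\delta'$, for any fixed $U$. Take $U=XG_\lambda(X)^{-1/2}$.

Call $(X,\mu)$ *compressible* if $\|X\|^2\le2^{3\ell}\mu$ and

$$d_{s\mu}(X)\le\ell^5\,(k+ws^{-p/2})\qquad\text{for }s=1,R,\dots,R^{2\ell}.$$

The following corollary is essentially the dense solver of [DS25].

**Corollary 2.7.** Let $(X,\mu)$ be compressible. In $\tilde O(\operatorname{size}(X)+w^2+k^\omega)$ operations we can build a solver for $G_\mu(X)$ of cost $\tilde O(\operatorname{size}(X)+w^2+k^2)$. Within the same bound we can compute estimates $\tilde\tau_i\in[\tau_i^\mu(X),16\tau_i^\mu(X)]$ for all rows.

*Proof.* Let $k_t=k+wR^{-pt/2}$, and let $h\ge1$ be least with $k_h\le2k$. Then $h\le\ell$ and $R^{ph}k^2\le R^p\max\{k^2,w^2\}$.

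For $t\ge1$, let $B_t$ be a sketch of $X$ with $\tilde O(k_t)$ rows, which gives (L1) by Lemma 2.6(a). Since $C_t$ has $\tilde O(k_t)$ rows, a sketch $T_t^\top$ with $\tilde O(k_t)$ rows gives (L2). Thus $R^{pt}N_t=\tilde O(R^{pt}k_t^2)=\tilde O(k^2+w^2)$ for $1\le t\le h$. Invert $G_{\lambda_h}(X_h)$ directly and apply Theorem 2.2 to get a solver $Z$.

Let $\bar X$ be $X$ stacked on $\sqrt\mu I$. Then $\|\bar XZx_i\|^2=x_i^\top ZG_\mu(X)Zx_i$ lies between $\tau_i^\mu(X)/4$ and $\tau_i^\mu(X)$. A Johnson–Lindenstrauss matrix $\Omega$ with $O(\ell)$ rows is likely to preserve all these squared norms within a factor of 2. Form $\Omega\bar XZ$ with $O(\ell)$ solver calls, and set $\tilde\tau_i=8\|\Omega\bar XZx_i\|^2$. ∎

**Lemma 2.8.** Let $\operatorname{rank}(X)\le d$ and $\|X\|^2\le2^{O(\ell)}\lambda$. Let $K=\Pi_1X\Pi_2^\top$ for independent sparse sketches with $\tilde O(d)$ rows. Then $\sigma_i^2(K)\le4\sigma_i^2(X)+3\lambda$. Moreover, a solver for $G_\lambda(K^\top)$ gives one for $G_\lambda(X)$, using $O(\ell)$ calls and $O(\ell)$ products with $X$, $\Pi_1$ and their transposes.

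*Proof.* Lemma 2.6(a) gives $G_\lambda(\Pi_1X)\approx_2G_\lambda(X)$ and $G_\lambda(K^\top)\approx_2G_\lambda((\Pi_1X)^\top)$. The first claim follows as in (2.1). For the second, apply Lemma 2.4 to $\Pi_1X$ and then Lemma 2.3. ∎

## 3 Sparse Levels via Row and Column Sampling

We now build a ladder whose levels become sparser. Throughout this section, $A$ is scaled so that $\hat\kappa_k\sigma_r\le1$. Then $\|A\|\le2^\ell$, and

$$\sum_{i=k+1}^{k+w}\sigma_i^p\le w,\qquad\text{so that}\quad\sigma_{k+w}\le1.\tag{3.1}$$

Let $\lambda_t=R^t$ and $k_t=k+w\lambda_t^{-p/2}$.

**Theorem 3.1 (Sparse ladder).** For $1\le h=O(\ell)$, we can build a ladder of height $h$ for $(A,1)$ in $\tilde O(N+k^\omega)$ operations, with the following properties.

(a) $N_t=\tilde O(k_t^2+N/\lambda_t)$ for $0\le t\le h$.

(b) The last level splits explicitly as $X_h=H+F+E$, where:

- the nonzeros of $H$ are covered by $\tilde O(k_h)$ rows and columns;
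- $F$ has $\tilde O(1)$ nonzeros in each column;
- $E$ has $\tilde O(N/\lambda_h^2)$ nonzeros;
- $F$ and $E$ are submatrices of $X_h$ padded with zeros.

### 3.1 Bounding the Scores by Peeling

Let $Y$ be a submatrix of $A$ or $A^\top$ with $\operatorname{rank}(Y)\le g$. Its singular values are at most those of $A$. Bound $x/(1+x)$ by $1$ for the first $k$ of them, by $x^{p/2}$ for the next $w$, and by $x$ for the rest. With (3.1), this gives

$$d_\lambda(Y)\le k+w\lambda^{-p/2}+g/\lambda.\tag{3.2}$$

Also, for any matrix $X$, any set $I\ni i$ and any $\mu\ge\lambda$, we have $G_\lambda(X)\succeq\frac\lambda\mu G_\mu(X_I)$. Therefore

$$\tau_i^\lambda(X)\le\frac\mu\lambda\,\tau_i^\mu(X_I).\tag{3.3}$$

We take $\mu$ large enough that the right side is cheap to estimate. This yields a good bound for half of the rows, and we repeat on the other half.

**Lemma 3.2 (Peeling).** Let $\lambda=\lambda_t$. In $\tilde O(N+k^\omega)$ operations we can find sets $[m]=I_1\supset I_2\supset\dots\supset\emptyset$, with $|I_{a+1}|=\lfloor|I_a|/2\rfloor$, such that the following holds. Put $\mu_a=\lambda+|I_a|/k_t$, and for $i\in I_a\setminus I_{a+1}$ put $u_i=k_t/|I_a|$. Then

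$$\frac{\mu_a}\lambda\,\tau_i^{\mu_a}(A_{I_a})\le64\Big(u_i+\frac1\lambda\Big)\quad\text{for }i\in I_a\setminus I_{a+1},\qquad\text{and}\qquad\sum_{i=1}^mu_i=O(\ell k_t).$$

The same statement holds for $A^\top$.

*Proof.* For $s\ge1$, inequality (3.2) and $k_t\le k+w$ give

$$d_{s\mu_a}(A_{I_a})\le k+ws^{-p/2}+k_t/s\le2(k+ws^{-p/2}).\tag{3.4}$$

So $(A_{I_a},\mu_a)$ is compressible. Since $w^2=O(N)$, Corollary 2.7 estimates its scores in $\tilde O(N+k^\omega)$ operations. Let $I_{a+1}$ consist of the $\lfloor|I_a|/2\rfloor$ rows with the largest estimates.

By (3.2), $d_{\mu_a}(A_{I_a})\le2k_t$, so the estimates sum to at most $32k_t$. Each row of $I_a\setminus I_{a+1}$ therefore has score at most $64k_t/|I_a|$. Multiplying by $\mu_a/\lambda=1+|I_a|/(k_t\lambda)$ gives the first claim. There are $O(\ell)$ rounds, and each contributes at most $k_t$ to $\sum_iu_i$. ∎

### 3.2 Column Scores After Row Sampling

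A row sample at level $\lambda$ can have many singular values of order $\sqrt\lambda$, so (3.2) no longer describes it. Its column scores are nevertheless controlled in expectation.

**Lemma 3.3.** Let $S$ be a random matrix with $\mathbb E[S^\top S]=2A^\top A$. For every fixed $J\subseteq[n]$, $j\in J$ and $\nu>0$,

$$\mathbb E\,\tau_j^\nu\big((S^\top)_J\big)\le2\,\tau_j^\nu\big((A^\top)_J\big).$$

*Proof.* Let $M$ be the principal submatrix of $S^\top S$ indexed by $J$. The score on the left equals

$$\big[M(M+\nu I)^{-1}\big]_{jj}=1-\nu\big[(M+\nu I)^{-1}\big]_{jj},$$

which is concave in $M\succeq0$. Apply Jensen's inequality, and then $\frac{2x}{2x+\nu}\le\frac{2x}{x+\nu}$. ∎

*Proof of Theorem 3.1.* Apply Lemma 3.2 to $A$ and to $A^\top$ at every level, and regard the outcomes as fixed.

**Rows.** For $1\le t\le h+1$, form $B_t$ by keeping row $i$ of $A$ with probability $\min\{1,64L(u_i+1/\lambda_t)\}$ and rescaling, where the $u_i$ belong to level $t$. All choices are independent. Inequality (3.3), Lemma 3.2 and Lemma 2.6(b) give (L1).

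Call row $i$ *heavy* at level $t$ if $u_i>1/\lambda_t$, and *light* otherwise. For a fixed set $I$ of rows, the scalar Chernoff bound gives, with probability $1-2^{-3\ell}$,

$$\#\{i\in I\text{ kept in }B_t\}=\tilde O\Big(1+\sum_{i\in I}(u_i+1/\lambda_t)\Big).\tag{3.5}$$

So (3.5) is likely to hold simultaneously for the set of all rows, the set of heavy rows, the support of each column, and the light part of each such support.

**Columns.** Fix $1\le t\le h$ and write $\lambda=\lambda_t$. Let $J_b$, $\nu_b$ and $v_j$ be the analogues of $I_a$, $\mu_a$ and $u_i$ for $A^\top$. For $j\in J_b\setminus J_{b+1}$, define

$$z_j=\frac{\nu_b}\lambda\,\tau_j^{\nu_b}\big((C_t^\top)_{J_b}\big).$$

By (3.3), $z_j\ge\tau_j^\lambda(C_t^\top)$. Since $\mathbb E[C_t^\top C_t]=2A^\top A$, Lemmas 3.3 and 3.2 give

$$\mathbb E\,z_j\le128\,(v_j+1/\lambda).$$

We next check that the $z_j$ can be estimated. Summing Lemma 3.3 over $j$ and using (3.4) for $A^\top$ gives $\mathbb E\,d_{s\nu_b}((C_t^\top)_{J_b})\le4(k+ws^{-p/2})$. Also, (L1) gives $\|C_t\|^2\le4\|A\|^2+2R\lambda\le2^{3\ell}\lambda$. By Markov's inequality for each $s$, all pairs $((C_t^\top)_{J_b},\nu_b)$ are compressible in a successful run. Since $\operatorname{size}(C_t)=O(N)$, Corollary 2.7 computes $\tilde z_j\in[z_j,16z_j]$ in $\tilde O(N+k^\omega)$ operations.

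Let $T_t$ keep column $j$ independently with probability $\min\{1,L\tilde z_j\}$ and rescale it. Lemma 2.6(b) gives (L2).

This probability is at most $\min\{1,16Lz_j\}$, which depends only on the row samples. Take any weights $c_j\ge0$ that do not depend on the samples. Markov's inequality, applied to the row samples and then to the column sample, gives

$$\sum_{j\text{ kept}}c_j=\tilde O\Big(\sum_jc_j\min\{1,v_j+1/\lambda\}\Big).\tag{3.6}$$

We use (3.6) for at most four weight vectors per level.

**Part (a).** Clearly $N_0=O(N)$, so let $t\ge1$. By (3.5), and by (3.6) with $c_j=1$, the matrix $C_tT_t$ has $\tilde O(k_t+N/\lambda)$ rows and columns.

Let $n_j$ be the number of nonzeros in column $j$ of $A$. By (3.5) at levels $t$ and $t+1$, column $j$ of $C_t$ has $\tilde O(c_j)$ nonzeros, where $c_j=\min\{n_j,\ k_t+n_j/\lambda\}$. Moreover,

$$c_j\min\{1,v_j+1/\lambda\}\le c_j\min\{1,v_j\}+c_j/\lambda\le k_tv_j+2n_j/\lambda.$$

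The sum over $j$ is $\tilde O(k_t^2+N/\lambda)$, so (3.6) proves (a).

**Part (b).** Let $t=h$, and call column $j$ heavy if $v_j>1/\lambda$. By (3.5) and (3.6), only $\tilde O(k_h)$ heavy rows and columns are kept. Let $H$ contain the entries of $X_h$ that lie in a heavy row or a heavy column.

By (3.5), column $j$ has $\tilde O(1+n_j/\lambda)$ nonzeros in the kept light rows. Let $F$ be the submatrix of $X_h$ on the light rows and the light columns with $n_j\le\lambda$. It has $\tilde O(1)$ nonzeros per column.

Let $E$ be the submatrix on the light rows and the light columns with $n_j>\lambda$. Apply (3.6) with $c_j=n_j/\lambda$ on these columns and $c_j=0$ elsewhere. This gives

$$\operatorname{nnz}(E)=\tilde O\Big(\sum_j\frac{n_j}\lambda\cdot\frac2\lambda\Big)=\tilde O(N/\lambda^2).\qquad∎$$

## 4 Fast Computations via Sparse Deflation

Section 4.1 builds the solver for the last level. Section 4.2 chooses the height of the ladder and adds up the costs.

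### 4.1 Solving the Last Level

**Theorem 4.1 (Base solver).** Let $X=X_h=H+F+E$ and $\lambda=\lambda_h$ be as in Theorem 3.1, and suppose that $k_h\le2k$. We can build a solver for $G_\lambda(X)$ of cost $\tilde O(\operatorname{size}(X)+k^2)$ in

$$\tilde O\big(\operatorname{size}(X)+k\operatorname{nnz}(E)+k^\omega\big)\quad\text{operations}.$$

The proof replaces $F$ and $E$ by matrices of rank $\tilde O(k)$. For $F$, it is enough to keep the largest rows.

**Lemma 4.2.** Suppose $F$ has at most $c$ nonzeros per column and $\sigma_{d+1}^2(F)\le\gamma$, where $\gamma>0$. Then at most $2cd$ rows have squared norm above $2\gamma$. The other rows form a matrix of squared spectral norm at most $2c\gamma$.

*Proof.* For any matrix with rows $f_i^\top$ and at most $c$ nonzeros per column, Cauchy–Schwarz in each column gives

$$\Big\|\sum_iy_if_i\Big\|^2\le c\sum_iy_i^2\|f_i\|^2.$$

This proves the second claim. Let $U$ consist of the $g$ rows of squared norm above $2\gamma$, each normalized to unit length. The same inequality gives $\|U\|^2\le c$, while $\sigma_{d+1}^2(U)\le\gamma/(2\gamma)=1/2$. Hence $g=\|U\|_F^2\le cd+g/2$. ∎

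**Lemma 4.3.** Suppose $E$ has at most $N$ columns and $\sigma_{d+1}^2(E)\le\gamma$, where $\gamma>0$ and $d\ge1$. Let $\Pi$ be a sparse sketch with $\tilde O(d)$ rows, and put

$$Y=\Pi(E^\top E)^\ell,\qquad\mu=N\gamma^{2\ell},\qquad P=Y^\top(YY^\top+\mu I)^{-1}Y.$$

Then $\|E-EP\|^2\le3\gamma$.

*Proof.* Let $Q=(E^\top E)^\ell$. Since $d_\mu(Q)\le d+1$, Lemma 2.6(a) gives $Y^\top Y+\mu I\succeq\frac12(Q^2+\mu I)$. Therefore

$$(I-P)^2\preceq I-P=\mu(Y^\top Y+\mu I)^{-1}\preceq2\mu(Q^2+\mu I)^{-1}.$$

Using $N\le2^\ell$, we obtain

$$\|E(I-P)\|^2\le\max_{x\ge0}\frac{2\mu x}{x^{2\ell}+\mu}\le2\mu^{1/(2\ell)}\le2\sqrt2\,\gamma.\qquad∎$$

*Proof of Theorem 4.1.* The assumption $k_h\le2k$ means that $\lambda\ge(w/k)^{2/p}$. By (3.1), $\sigma_{2k+1}^p(A)\le\max\{1,w/k\}$, so $\sigma_{2k+1}^2(A)\le\lambda$. Now (2.1) gives $\sigma_{2k+1}^2(X)\le7\lambda$, and the same bound holds for the submatrices $F$ and $E$.

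Apply Lemmas 4.2 and 4.3 with $d=2k$ and $\gamma=7\lambda$. Let $F_1$ contain the large rows of $F$, and define

$$\hat X=H+F_1+EP.$$

Then $\operatorname{rank}(\hat X)=\tilde O(k)$ and $\|X-\hat X\|^2=\tilde O(\lambda)$. Hence $G_\lambda(X)\approx_{\tilde O(1)}G_\lambda(\hat X)$. By Lemmas 2.3 and 2.8, it suffices to multiply quickly by $\hat X$ and $\hat X^\top$, to compute $K=\Pi_1\hat X\Pi_2^\top$, and to invert $G_\lambda(K^\top)$.

We never form $Y$. We work only on the nonzero rows and columns of $E$, so a product with $Y$ or $Y^\top$ costs $\tilde O(\operatorname{nnz}(E)+k)$. The three matrices

$$YY^\top,\qquad\Pi_1EY^\top,\qquad\Pi_2Y^\top$$

have $\tilde O(k)$ rows and columns. Computing them one column at a time takes $\tilde O(k\operatorname{nnz}(E)+k^2)$ operations. We then obtain

$$K=\Pi_1(H+F_1)\Pi_2^\top+(\Pi_1EY^\top)(YY^\top+\mu I)^{-1}(\Pi_2Y^\top)^\top$$

and $G_\lambda(K^\top)^{-1}$ in $\tilde O(\operatorname{size}(X)+k^\omega)$ further operations. With both inverses stored, a product with $\hat X$, $\hat X^\top$ or $G_\lambda(K^\top)^{-1}$ costs $\tilde O(\operatorname{size}(X)+k^2)$. ∎

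### 4.2 Total Cost

The height of the ladder trades the cost of building the solver against the cost of applying it.

**Corollary 4.4.** Let $\hat\sigma\ge\hat\kappa_k\sigma_r$ and $1\le\Lambda\le N$. In $\tilde O(N+k^\omega+kN/\Lambda^2)$ operations we can build a solver for $A^\top A+\hat\sigma^2I$ of cost $\tilde O(N+k^2\Lambda^p)$.

*Proof.* Scale so that $\hat\sigma=1$. Let $h\ge1$ be least with $\lambda_h\ge\max\{\Lambda,(w/k)^{2/p}\}$. Then $h=O(\ell)$, $k_h\le2k$, and $\lambda_h^pk^2\le R^p\max\{k^2\Lambda^p,w^2\}$. Theorems 3.1 and 4.1 give the bound on the construction.

For $t\le h$, Theorem 3.1(a) and $p\le1$ give

$$\lambda_t^p(N_t+k^2)=\tilde O\big(\lambda_t^pk^2+w^2+N\lambda_t^{p-1}\big)=\tilde O(N+k^2\Lambda^p).$$

Theorem 2.2 now bounds the cost of the solver. ∎

We can now state the main result. For the moment, the algorithm is given $\ell$, $k$, $r$, and estimates $\sigma\in[\sigma_r/2,\sigma_r]$ and $\hat\sigma\in[\hat\kappa_k\sigma_r,2\hat\kappa_k\sigma_r]$. Remark 4.7 removes all of these except $\ell$.

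**Theorem 4.5 (Main result).** Fix $p\in(1/2,1]$. Let $A\in\mathbb R^{m\times n}$ have $N$ nonzeros and rank $r$, and let $x^*$ be the minimum-norm solution of a consistent system $Ax=b$. Let $1\le k<r$ and $\epsilon,\delta\in(0,1/2]$. There is an algorithm that, with probability $1-\delta$, returns $x$ with $\|x-x^*\|\le\epsilon\|x^*\|$ using

$$\tilde O\Big(\big(N+w^2\hat\kappa_k+k^\omega+\Delta\big)\log(1/\epsilon)\Big)\quad\text{operations},$$

where $w$ and $\hat\kappa_k$ are defined in (1.4), and

$$\Delta=k^{2+p/2}\min\{\hat\kappa_k,k\}^{1-p/2}\le k^3.$$

If $N>r^2$, the term $\Delta$ can be omitted.

*Proof.* Let $\chi=\hat\sigma/\sigma\in[\hat\kappa_k,4\hat\kappa_k]$. Given a solver $Z$ for $AA^\top+\sigma^2I$, run

$$x_{t+1}=x_t-A^\top Z(Ax_t-b),\qquad x_0=0.$$

This is the regularized projection step of [DNRY25] with all rows in one block. The error lies in the row space of $A$, where $A^\top ZA$ has eigenvalues in $[1/4,1]$. So each step multiplies the norm of the error by at most $3/4$. We distinguish three cases.

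*Case 1: $N\le r^2$, and either $\chi\le k$ or $k\le w$.* Here $N\le w^2$. Apply Corollary 4.4 to $A^\top$ with $\Lambda=\max\{1,\sqrt{k/\chi}\}$. The construction takes $\tilde O(N\chi+k^\omega)$ operations. Lemma 2.3 then gives $Z$ with $O(\chi)$ calls, at cost $\tilde O(N\chi+k^2\Lambda^p\chi)$. The last term is $O(\Delta)$ if $\chi\le k$, and at most $w^2\chi$ otherwise.

*Case 2: $N\le r^2$ and $\chi>k>w$.* Here we do not need $Z$. All but $2k$ of the singular values are at most $\sigma_{k+w}\le\chi\sigma_r$. Run conjugate gradient on $AA^\top y=b$ and put $x=A^\top y$. The energy norm of the error in $y$ is $\|x-x^*\|$, and it falls by a factor $\epsilon$ within $2k+O(\chi\log(1/\epsilon))$ iterations [AL86]. Since $k<\chi$, this costs $O(w^2\chi\log(1/\epsilon))$.

*Case 3: $N>r^2$.* Here $w=r$. Scale so that $\hat\sigma=1$, and apply Lemma 2.8 to $A^\top$ with $d=r$ and $\lambda=\sigma^2$. The resulting $K$ is computed in $\tilde O(N)$ operations. It has size $\tilde O(r^2)$ and rank at most $r$, and $\sigma_i^2(K)\le7\sigma_i^2(A)$. By (3.2),

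$$d_s(K^\top)\le7d_s(A)\le14(k+ws^{-p/2})\qquad\text{for }s\ge1,$$

so $(K^\top,1)$ is compressible. Corollary 2.7 and Lemma 2.3 give a solver for $G_{\sigma^2}(K^\top)$ of cost $\tilde O(r^2\chi)$, built in $\tilde O(r^2+k^\omega)$ operations. Lemma 2.8 turns it into $Z$, of cost $\tilde O(N+r^2\chi)$.

Each run succeeds with probability at least $1/2$. Interleave $O(\log(1/\delta))$ independent runs, and stop at the first iterate with

$$\|Ax-b\|\le\epsilon2^{-\ell}\|b\|.\tag{4.1}$$

Every iterate lies in the row space of $A$, even in a failed run. Since $\sigma_1/\sigma_r\le2^\ell$, the test (4.1) implies $\|x-x^*\|\le\epsilon\|x^*\|$. A successful run passes the test once its relative error is $\epsilon2^{-2\ell}$. ∎

**Corollary 4.6.** Omitting the factor $\log(1/\epsilon)$, the system can be solved in:

1. $\tilde O(N\kappa_k+k^3)$ operations with classical matrix multiplication;
2. $\tilde O(N\kappa_k+k^\omega\kappa_k^{3-\omega})$ operations if $\omega>9/4$;
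3. $\tilde O(N\kappa_k+k^\omega)$ operations if $N\ge k^{9/4+c}$ for a constant $c>0$.

*Proof.* We have $\hat\kappa_k\le\kappa_k$ and $w^2=O(N)$, which gives the first bound. For the second, take $p=\min\{1,2\omega-4\}$. Then $1-p/2\ge3-\omega$, so

$$\Delta=k^3\min\{\hat\kappa_k/k,1\}^{1-p/2}\le k^\omega\kappa_k^{3-\omega}.$$

For the third, take $p=\min\{1,\frac12+2c\}$, so that $\Delta\le N\kappa_k$. ∎

**Remark 4.7 (Parameters).** Given $\ell$, there are $\tilde O(1)$ ways to guess $k$, $r$, $\sigma$, $\hat\sigma$ up to factors of 2 and to choose one of the three cases. Rounding $k$ and $r$ upward changes the costs by constant factors. All guesses can be interleaved and checked by (4.1). So, like the Krylov bound (1.1), Theorem 4.5 holds for the best $k$ without knowing it.

**Remark 4.8 (Least squares).** For an inconsistent system, build a solver $Z$ for $A^\top A+\sigma^2I$ in the same way and iterate $x\leftarrow x-ZA^\top(Ax-b)$. In Case 2, use conjugate gradient on the normal equations. Stop each run at the stated budget and return the smallest residual. This gives $\|A(x-x^*)\|\le\epsilon\|Ax^*\|$ for the least squares solution $x^*$ at the same cost.

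## 5 Improved Bound for Positive Definite Systems

For positive definite matrices, the condition number can be replaced by its square root, as it is for the CD++ algorithm of [DNRY25]. For dense positive definite matrices, [DS25] allows all $p>1/4$, which we do not recover.

**Theorem 5.1.** Let $A$ be positive definite with $N$ nonzeros, and let $\chi=\sqrt{\hat\kappa_k}$. With probability $1-\delta$, we can find $x$ with $\|x-x^*\|_A\le\epsilon\|x^*\|_A$ using

$$\tilde O\Big(\big(N\chi+k^\omega+k^{2+p/2}\min\{\chi,k\}^{1-p/2}\big)\log(1/\epsilon)\Big)\quad\text{operations}.$$

In particular, $\tilde O((N\sqrt{\kappa_k}+k^3)\log(1/\epsilon))$ operations suffice.

*Proof.* If $\chi>k>w$, conjugate gradient needs $2k+O(\chi\log(1/\epsilon))$ iterations, as in Case 2 above.

Otherwise, scale so that $\hat\sigma=1$ and let $M=A+I$. Since $(x+1)^p\le x^p+1$, the $p$-mean of the eigenvalues of $M$ over the window in (1.4) is at most $2^{1/p}\le4$. Corollary 4.4 for $M$, with $\Lambda=\max\{1,\sqrt{k/\chi}\}$, gives a solver for $M^2+16I\approx_{17}M^2$.

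With $O(\ell)$ calls, Lemma 2.3 gives a symmetric $Z$ such that $\|Z-M^{-2}\|\le1/(2\|M\|^2)$. The symmetric matrix $Y=(MZ+ZM)/2$ then satisfies $\|Y-M^{-1}\|\le1/(2\|M\|)$, so $Y\approx_2M^{-1}$.

Since $A\preceq M\preceq O(\chi^2)A$, Lemma 2.3 solves $Ax=b$ with $O(\chi\log(1/\epsilon))$ products with $Y$ and $A$. The costs add up as in Case 1, and the test (4.1) again boosts the success probability. ∎

## 6 Limits of Averaging

The definition (1.4) uses a window of $\sqrt N$ singular values and an exponent $p>1/2$. We show that a polynomially longer window, or an exponent below $1/2$, would give a faster solver for general dense systems. This is a reduction and not an unconditional lower bound. It uses block-diagonal padding, as does the conditional lower bound of [DMY25].

For $\alpha\in[1/2,1]$ and $p>0$, let $\kappa^{(\alpha,p)}$ be given by (1.4) with $k=0$ and $w=\min\{\lceil N^\alpha\rceil,r\}$.

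**Theorem 6.1.** Suppose that every invertible system can be solved to high accuracy in $\tilde O(N\kappa^{(\alpha,p)})$ operations. Then every $d\times d$ system with singular values in $[1,\kappa]$ can be solved to the same accuracy in $\tilde O(d^2+(d\kappa^p)^{1/\alpha})$ operations.

*Proof.* Given such a matrix $B$, let $s=\lceil\max\{d^2,(d\kappa^p)^{1/\alpha}\}\rceil$. Let $A=\operatorname{diag}(B,I_s)$ and pad the right-hand side with zeros. Then $s\le N\le2s$, the window has length at least $s^\alpha$, and

$$\big(\kappa^{(\alpha,p)}\big)^p\le1+d\kappa^p/s^\alpha\le2.$$

So the assumed algorithm takes $\tilde O(s)$ operations. ∎

For $\alpha=1/2$ and $p<1/2$, the conclusion is a dense solver of cost $\tilde O(d^2\kappa^{2p})$, which is sublinear in $\kappa$. For $\alpha>1/2$ and any finite $p$, it is a solver of cost $\tilde O(d^2)$ for all $\kappa\le d^{(2\alpha-1)/p}$. The case $\alpha=1$ is the sparse averaged bound asked about in [A+26]. For $\kappa$ a small power of $d$, either conclusion would improve polynomially on $\tilde O(\min\{d^2\kappa,d^\omega\})$, the best bound we know of.

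## 7 Conclusions

Large outlying singular values can be removed from an arbitrary sparse system with a polylogarithmic number of passes over its nonzeros and an additive cost that depends only on $k$. This extends the beyond-Krylov guarantee of Kaczmarz++ to sparse inputs and lowers each of its terms, up to logarithmic factors.

The bound $\tilde O(N\kappa_k+k^\omega)$ remains open for $\omega<3$ when $\kappa_k$ is large and $N\le k^{9/4+o(1)}$. Our method meets two obstacles there. Subspace iteration is affordable only after sampling, which increases the number of calls to the last level. Also, every outer iteration applies a dense $k\times k$ matrix, which costs more than a pass over the input when $N<k^2$. A numerically stable version of the algorithm is another open problem.
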